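\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\Var{\operatorname{Var}}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\osc{\operatorname{osc}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\cN{\mathcal N}
\newcommand\gL{\Lambda}
\newcommand\eps{\varepsilon}
\newcommand\dd{\,\mathrm d}
\newcommand\ii{\mathrm i}
\newcommand\dto{\overset{\mathrm d}{\longrightarrow}}

\begin{document}
\title[The density of states in two dimensions]
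{Continuity of the density of states and central limit theorems
for the Anderson model in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the density of states of the Anderson model on $\Z^2$ is
continuous whenever the single-site distribution has a bounded density.
There is no restriction on the energy or on the strength of the disorder,
and a constant magnetic field is allowed. For Gaussian and uniform
potentials we obtain H\"older continuity. We also prove, for every
single-site distribution, that the number of eigenvalues below a given
energy in a large square is asymptotically normal, and we determine when the
limiting variance is positive. The main proof treats this number as an
additive functional on a quadtree, and needs no information on localization.
\end{abstract}
\maketitle

\section{Introduction}

We study the Anderson model $H=H_0+V$ on $\ell^2(\Z^2)$. Here $H_0$ is
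nearest-neighbour hopping, possibly in a constant magnetic field, and the
potentials $V_x$ are i.i.d.\ with distribution $\mu$. The \emph{integrated
density of states} $n(E)$ is the asymptotic number of eigenvalues $\le E$
per site. Precise definitions are given in Section~\ref{Sprel}.

If $\mu$ has a bounded density, then $n$ is Lipschitz continuous by
Wegner's estimate \cite{Wegner}. The \emph{density of states} $\rho=n'$ is
thus a bounded function, defined almost everywhere. The question whether it
has any further regularity goes back at least to Edwards and Thouless
\cite{ET}; see \cite{KM} for a survey. Smoothness is known, under conditions
on $\mu$, in one dimension \cite{ST,CK}, on strips \cite{KS}, at large
disorder or energy \cite{CFS,BCKP}, and in the regime of localization
\cite{DKM}. For the Cauchy distribution $\rho$ is explicit \cite{Lloyd}.
These results do not cover, for example, the bulk of the spectrum for a weak
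uniform or Gaussian potential on $\Z^2$. To our knowledge it has been open
even whether $\rho$ is continuous there.

Our main result (Theorem~\ref{TD}) settles this in two dimensions: $\rho$ is
continuous on the whole real line for every $\mu$ with a bounded density.
The magnetic case includes quantum Hall models, in which localization is
known to break down at some energies \cite{BES}. For Gaussian and uniform
potentials we also prove H\"older continuity (Theorem~\ref{TH}).

The method also gives a central limit theorem for the eigenvalue counting
function, for every $\mu$ and at every energy (Theorem~\ref{TC}). Such a
theorem is known in one dimension \cite{Rez}. The results that we know in
higher dimensions concern $\Tr f(H)$ for polynomial \cite{GW} or
continuously differentiable \cite{Dolai} $f$, and so exclude the counting
function.

The proof adapts the method used by Janson \cite{Janson} for additive
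functionals of random tries. It has three parts.

\smallskip
(1) A square is cut recursively into independent smaller squares. The
counting function is the sum of the counting functions of the pieces and a
remainder, the \emph{toll}. As in \cite[Theorem 5.3]{Janson}, variance
asymptotics and asymptotic normality follow once the variance of the toll
is negligible compared with the volume.

\smallskip
(2) In \cite{Janson} this last property is a hypothesis. Here it has to be
proved, since the toll in a square of side $L$ is only known to be $O(L)$,
which is the order of the fluctuations themselves. We use the fact that
the corresponding bound holds on all smaller scales simultaneously.

\smallskip
(3) As in \cite[Lemma 3.6 and Remark 3.7]{Janson}, the derivative of the
mean is recovered from covariances with the input. The estimate of the toll
makes these covariances converge uniformly in the energy, and this leads to
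the continuity of $\rho$.

\smallskip
The principle behind (2) is that of Imry and Ma \cite{IM}, made rigorous by
Aizenman and Wehr \cite{AW}: in two dimensions a boundary term cannot absorb
Gaussian fluctuations from the bulk. Dario, Harel and Peled \cite{DHP} gave
a quantitative version for spin systems, with $\log\log$ rates like ours.
Su \cite{Su} recently proved central limit theorems for planar Euclidean
optimization problems by a boundary comparison method. We therefore do not
claim the general principle as new; the contribution of this paper is its
consequences for the spectrum. We prove the version that we need in full.

The main results are stated in Section~\ref{Smain} and applied in
Section~\ref{Sappl}. Section~\ref{Sgen} contains the general theorems, which
are proved in Section~\ref{Spfgen}. Theorems~\ref{TD} and~\ref{TC} are
deduced in Sections~\ref{SpfD} and~\ref{SpfC}. Theorem~\ref{TH} uses a
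different argument, given in Appendix~\ref{AH}.

\section{Preliminaries}\label{Sprel}

\subsection{Notation}
Except in the appendix, $C$ denotes absolute constants that may change from
line to line. We write $\cN(0,\sigma^2)$ for the normal distribution,
allowing $\sigma=0$, and $d_W$ for the $L^1$ Wasserstein distance. Let
\[
 \eps(\ell):=(\log\log\ell)^{-1/2},\qquad \ell\ge16 .
\]
Let $\gL_L:=\{0,\dots,L-1\}^2$. For a rectangle $B\subset\Z^2$, let $s(B)$
be the number of sites along its longest side.

\subsection{Functions of independent variables}
Let $Z$ be a bounded function of independent random elements
$\xi_1,\dots,\xi_k$. For a group $I$ of these, $\Var_IZ$ is the conditional
variance given all variables outside $I$, and $\osc_IZ$ is the supremum of
the changes in $Z$ that can be caused by changing only the variables in $I$.

The Hoeffding decomposition $Z-\E Z=\sum_{S\ne\emptyset}Z_S$ has orthogonal
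terms, with $Z_{\{i\}}=\E(Z\mid\xi_i)-\E Z$ and
$\E\Var_iZ=\sum_{S\ni i}\E Z_S^2$. Hence
\begin{equation}\label{ES}
 \sum_i\Var\E(Z\mid\xi_i)\le\Var Z\le\sum_i\E\Var_iZ,
\end{equation}
where the upper bound is the Efron--Stein inequality. If $\osc_iZ\le c$ for
all $i$, the bounded differences inequality \cite{BLM} gives
\begin{equation}\label{BD}
 \P(|Z-\E Z|>t)\le2e^{-2t^2/(kc^2)} .
\end{equation}
If $X_i$ are independent and centred, with total variance $s^2>0$, then the
$d_W$ distance between $\sum X_i$ and $\cN(0,s^2)$ is at most
$Cs^{-2}\sum\E|X_i|^3$; see \cite{Goldstein}. It is also at most $2s$, so
for every $s\ge0$,
\begin{equation}\label{BE}
 d_W\Bigl(\sum X_i,\cN(0,s^2)\Bigr)\le C\Bigl(\sum\E|X_i|^3\Bigr)^{1/3}.
\end{equation}

\subsection{The model}
Let $(H_0\psi)(x):=\sum_{y\sim x}a_{xy}\psi(y)$, where
$a_{yx}=\overline{a_{xy}}$ and $|a_{xy}|=1$ for neighbours $x\sim y$, and
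$a_{xy}=0$ otherwise. We assume that the product of the $a_{xy}$
counterclockwise around a unit square is the same for all unit squares.
The standard model, with \emph{zero field}, has $a_{xy}=1$ for $x\sim y$.

For finite $\gL\subset\Z^2$, let $H_\gL$ be the principal submatrix of
$H=H_0+V$ indexed by $\gL$, and let $N_\gL(E)$ be the number of its
eigenvalues in $(-\infty,E]$. This is a nonincreasing function of each
$V_x$. We put $N_L:=N_{\gL_L}$. The restrictions of $H_0$ to a rectangle
and to a translate of it are conjugate by a diagonal unitary matrix. Hence
all spectral quantities used below are covariant under translations of
rectangles.

\subsection{Nearly additive functionals}
Suppose that for every finite $\gL$ we are given a measurable real function
$\Phi(\gL)$ of $(V_x)_{x\in\gL}$, with $\Phi(\emptyset)=0$. We call $\Phi$
\emph{$K$-additive} if it is covariant under translations of rectangles,
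$|\Phi(\{x\})|\le K$, and
\begin{equation}\label{cut}
 |\Phi(\gL)-\Phi(B)-\Phi(\gL\setminus B)|\le Ks(B)
\end{equation}
for every rectangle $B\subseteq\gL$ and all values of $V$. Taking $B=\{x\}$
shows that
\begin{equation}\label{one}
 \osc_x\Phi(\gL)\le4K .
\end{equation}

\begin{example}\label{Ef}
Let $f:\R\to\R$ have finite total variation $|f|_{\rm TV}$. By interlacing,
a Hermitian perturbation of rank $r$ changes $\Tr f$ of a Hermitian matrix
by at most $r|f|_{\rm TV}$. At most $4s(B)$ edges leave $B$, and deleting
one edge is a perturbation of rank two. Hence $\Phi(\gL):=\Tr f(H_\gL)$ is
$K_f$-additive, with $K_f:=8|f|_{\rm TV}+\sup|f|$. In particular,
$N_\gL(E)$ is $9$-additive for every $E$, and
\begin{equation}\label{cutN}
 |N_\gL(E)-N_B(E)-N_{\gL\setminus B}(E)|\le8s(B).
\end{equation}
\end{example}

\subsection{The integrated density of states}
Let $n_L(E):=L^{-2}\E N_L(E)$. By \eqref{cutN},
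$|n_{k\ell}-n_\ell|\le8/\ell$, and thus $|n_k-n_\ell|\le8/k+8/\ell$. So
$n_L$ converges uniformly, and its limit is the integrated density of
states $n$. Tiling large squares by translates of a rectangle $B$ gives in
the same way
\begin{equation}\label{mean}
 \bigl|\E N_B(E)-|B|\,n(E)\bigr|\le8s(B).
\end{equation}
An eigenvector of $H_{\gL_L}$ is determined by its values in the first
column. Hence the jumps of $n_L$ are at most $1/L$, and $n$ is continuous.
We write $N_B^0$ and $n^0$ for these functions when $V=0$, and extend them to
$E=\pm\infty$ by taking limits.

\section{The density of states and a central limit theorem}\label{Smain}

\begin{theorem}\label{TD}
Suppose that $\mu$ has a bounded density. Then $n$ is continuously
differentiable on $\R$. Moreover, $n_L$ is continuously differentiable for
$L\ge2$, and $\rho_L:=n_L'$ converges to $\rho:=n'$ uniformly on bounded
intervals.
\end{theorem}

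\begin{remark}
Consequently, the expected number of eigenvalues of $H_{\gL_L}$ in an
interval $I_L$ is $(\rho(E)+o(1))L^2|I_L|$ whenever $I_L$ shrinks to $E$.
This holds for every $E$, however short the intervals are.
\end{remark}

For the two most common distributions we can say more.

\begin{theorem}\label{TH}
Let $\mu$ be a nondegenerate Gaussian distribution, or the uniform
distribution on a bounded interval. There is $c=c(\mu)>0$ such that, on
every bounded interval, $\rho$ is H\"older continuous with exponent $c$ and
$\rho_L-\rho=O(L^{-c})$ uniformly.
\end{theorem}

The next theorem allows any $\mu$, for example a Bernoulli distribution.
Let $v_-\ge-\infty$ and $v_+\le\infty$ be the infimum and supremum of the
support of $\mu$.

\begin{theorem}\label{TC}
Let $\mu$ be arbitrary.
\begin{enumerate}
\item If $f$ has bounded variation, then
$\sigma_f^2:=\lim_{L\to\infty}L^{-2}\Var\Tr f(H_{\gL_L})$ exists, and
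\begin{equation}\label{clt}
 \frac{\Tr f(H_{\gL_L})-\E\Tr f(H_{\gL_L})}{L}\dto\cN(0,\sigma_f^2)
\end{equation}
with all moments. For $L\ge16$, the $d_W$ distance between the two sides is
at most $CK_f\eps(L)$. The convergence holds jointly for finitely many $f$.
\item In particular, $L^{-1}(N_L(E)-\E N_L(E))\dto\cN(0,\sigma(E)^2)$ for
some $\sigma(E)\ge0$, uniformly in $E$. We have
\begin{equation}\label{crit}
 \sigma(E)>0\iff n^0(E-v_+)<n^0(E-v_-).
\end{equation}
For zero field, this means that $v_-<v_+$ and $v_--4<E<v_++4$.
\item If $\mu$ has a bounded density, then $\sigma(E)$ is continuous in
$E$, and $\sigma(E)>0$ whenever $\rho(E)>0$.
\end{enumerate}
\end{theorem}

In dimension $d\ge3$ the boundary term $L^{d-1}$ exceeds the order $L^{d/2}$
of the fluctuations, and our proofs do not apply. We leave the following
open.

\begin{problem}
Do Theorems~\ref{TD} and~\ref{TC} have analogues on $\Z^d$, $d\ge3$? In two
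dimensions, is $\rho$ infinitely differentiable in the cases of
Theorem~\ref{TH}?
\end{problem}

\section{Applications}\label{Sappl}

\subsection{Individual eigenvalues}
Let $E_{L,k}$ be the $k$th smallest eigenvalue of $H_{\gL_L}$.

\begin{theorem}
Suppose that $\mu$ has a bounded density, that $\rho(E)>0$, and that $k_L$
are integers with $k_L/L^2\to n(E)$. For large $L$ there is a unique
$\gamma_L$ with $\E N_L(\gamma_L)=k_L$, and
\[
 L\,(E_{L,k_L}-\gamma_L)\dto\cN\bigl(0,\sigma(E)^2/\rho(E)^2\bigr).
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{TD}, $\rho_L\ge\rho(E)/2$ in a fixed neighbourhood of $E$
for large $L$. Hence $\gamma_L$ exists, is unique, and tends to $E$. Fix $t$
and let $E':=\gamma_L+t/L$. Then $E_{L,k_L}\le E'$ if and only if
$N_L(E')\ge k_L$. By Theorem~\ref{TD} again,
\[
 \frac{\E N_L(E')-k_L}{L}=L\int_{\gamma_L}^{E'}\rho_L\to t\rho(E).
\]
By Theorem~\ref{TC}(ii) and (iii), $L^{-1}(N_L(E')-\E N_L(E'))$ converges in
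distribution to $\cN(0,\sigma(E)^2)$, and $\sigma(E)>0$. The result follows.
\end{proof}

\subsection{Alloys with a fixed composition}
Let $\mu=p\delta_{v_-}+(1-p)\delta_{v_+}$, with $0<p<1$ and $v_-<v_+$. Let
$M_L$ be the number of $x\in\gL_L$ with $V_x=v_-$, and let
$m_L:=\lfloor pL^2\rfloor$. Conditioning on $M_L=m_L$ gives the analogue of
the fixed $n$ model in \cite{Janson}. As there, we use the monotonicity
argument of Nerman \cite{Nerman}.

\begin{theorem}
For every $E$ the limit $\kappa:=\lim L^{-2}\Cov(N_L(E),M_L)$ exists.
Conditioned on $M_L=m_L$, and with $\E$ the unconditioned expectation,
\[
 \frac{N_L(E)-\E N_L(E)}{L}\dto
 \cN\Bigl(0,\sigma(E)^2-\frac{\kappa^2}{p(1-p)}\Bigr).
\]
\end{theorem}

\begin{proof}
Let $X_L$ be the left-hand side and $Y_L:=(M_L-m_L)/L$. Apply
Theorem~\ref{TG} below to linear combinations of $N_L(E)$ and $M_L$. This
shows that $\kappa$ exists and that, without conditioning, $(X_L,Y_L)$
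converges to a centred normal vector $(X,Y)$. Write
$X=X'+\kappa Y/(p(1-p))$. Then $X'$ is independent of $Y$ and has the
asserted distribution. Since lowering a potential cannot decrease $N_L(E)$,
$\P(X_L\le t\mid M_L=m)$ is nonincreasing in $m$. Thus, for $\delta>0$,
\[
 \P(X_L\le t\mid 0\le Y_L\le\delta)\le\P(X_L\le t\mid Y_L=0)
 \le\P(X_L\le t\mid-\delta\le Y_L\le0).
\]
Let $L\to\infty$ and then $\delta\to0$. Both bounds tend to $\P(X'\le t)$ at
every continuity point $t$.
\end{proof}

\section{General theorems for additive functionals}\label{Sgen}

The first theorem concerns independent variables attached to the leaves of
a quadtree. We label the nodes by words over $\{1,2,3,4\}$, and identify a
word $\beta$ with the group of variables $\xi_\alpha$ such that $\beta$ is a
prefix of $\alpha$.

\begin{theorem}\label{TT}
Let $J\ge2$, and let $Z$ be a function of independent random elements
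$\xi_\alpha$, $\alpha\in\{1,2,3,4\}^J$. Suppose that
$\osc_\beta Z\le K2^{-|\beta|}$ for every word $\beta$ with
$0\le|\beta|\le J$. Then $\Var Z\le CK^2/\log J$.
\end{theorem}

Any single level of the tree gives $\Var Z\le K^2$ by \eqref{ES}. The gain
comes from combining the levels.

Now let $\Phi$ be $K$-additive and write $\Phi_L:=\Phi(\gL_L)$. For
$\ell\le L$, let $\mathcal B$ be a family of $\lfloor L/\ell\rfloor^2$
disjoint squares of side $\ell$ in $\gL_L$, and define the toll
\[
 R_{L,\ell}:=\Phi_L-\sum_{B\in\mathcal B}\Phi(B).
\]
Define also the average response to a single potential,
\begin{equation}\label{hL}
 h_L(v):=L^{-2}\sum_{x\in\gL_L}\bigl(\E(\Phi_L\mid V_x=v)-\E\Phi_L\bigr).
\end{equation}

\begin{theorem}\label{TG}
Let $\Phi$ be $K$-additive, and let $16\le\ell\le L$.
\begin{enumerate}
\item $\Var R_{L,\ell}\le CK^2L^2\bigl(\eps(\ell)^2+\ell/L\bigr)$.
\item There is $\sigma\ge0$ such that
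$|L^{-1}(\Var\Phi_L)^{1/2}-\sigma|\le CK\eps(L)$ and
\[
 d_W\bigl(L^{-1}(\Phi_L-\E\Phi_L),\cN(0,\sigma^2)\bigr)\le CK\eps(L).
\]
All moments converge to those of $\cN(0,\sigma^2)$.
\item There is $h\in L^2(\mu)$ such that
$\|h_L-h\|_{L^2(\mu)}\le CK\eps(L)$. Moreover, $\|h\|_{L^2(\mu)}\le\sigma$.
\end{enumerate}
\end{theorem}

\section{Proofs of the general theorems}\label{Spfgen}

We first show that a bounded function of many variables, each with a small
effect, can come close to equality in the Efron--Stein inequality only if
its variance is small.

\begin{lemma}\label{Lstep}
Let $0<\delta\le1$. Let $Z$ be a function of independent
$\xi_1,\dots,\xi_k$ with values in an interval of length $1$, and suppose
that $\osc_iZ\le\delta/24$ for all $i$. Put $D:=\sum_i\E\Var_iZ-\Var Z$.
Then
\[
 \Var Z\le\delta+e^{576/\delta}D .
\]
\end{lemma}

\begin{proof}
Assume $\E Z=0$, so $|Z|\le1$. The variables $Y_i:=\E(Z\mid\xi_i)$ are
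independent and centred, and $|Y_i|\le\delta/24$. Let $Y:=\sum Y_i$ and
$u:=\Var Y\le1$. The Hoeffding decomposition gives
\begin{equation}\label{defect}
 D=\sum_{S\neq\emptyset}(|S|-1)\E Z_S^2\ge\E(Z-Y)^2=\Var Z-u .
\end{equation}
If $u\le\delta$ we are done, so suppose $u>\delta$.

Let $t:=12/u$. Then $t\ge12$ and $|2tY_i|\le1$. We have
$1+x+x^2/3\le e^x\le1+x+x^2$ for $|x|\le1$, and $1+y/3\ge e^{y/4}$ for
$0\le y\le1$. By independence,
\[
 \E e^{tY}\ge e^{t^2u/4}=e^{3t},\qquad
 \E e^{2tY}\le e^{4t^2u}\le e^{576/\delta}.
\]
The Cauchy--Schwarz inequality now gives
\[
 1\le e^{3t}-e^{2t}\le\E\bigl(e^{tY}\mathbf 1\{Y>2\}\bigr)
 \le\bigl(e^{576/\delta}\P(Y>2)\bigr)^{1/2}.
\]
Since $|Z-Y|\ge1$ when $Y>2$, \eqref{defect} yields
$D\ge\P(Y>2)\ge e^{-576/\delta}$. Hence $\Var Z\le1\le e^{576/\delta}D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TT}]
We may assume $K=1$. Let $A_j:=\sum_{|\beta|=j}\E\Var_\beta Z$. By
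\eqref{ES}, applied conditionally within each group,
\[
 \Var Z=A_0\le A_1\le\dots\le A_J\le4^J\cdot4^{-J}=1 .
\]
In particular, it suffices to consider large $J$. Let
\[
 \delta:=1152/\log J\le1,\qquad m:=\lceil\log_2(24/\delta)\rceil .
\]
Suppose that $|\beta|=j\le J-m$, and fix the variables outside $\beta$. Then
Lemma~\ref{Lstep} applies to $2^jZ$, as a function of the $4^m$ groups
$\beta\gamma$ with $|\gamma|=m$. Take expectations in its conclusion,
multiply by $4^{-j}$, and sum over $\beta$. Since $e^{576/\delta}=\sqrt J$,
we obtain
\[
 A_0\le A_j\le\delta+\sqrt J\,(A_{j+m}-A_j).
\]
Let $q:=\lfloor J/m\rfloor$ and average over $j=0,m,\dots,(q-1)m$. The sum
telescopes, and $A_0\le\delta+\sqrt J/q$. This is $O(1/\log J)$, because
$m=O(\log\log J)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TG}]
(i): Fix $B\in\mathcal B$ and the potentials outside $B$. Divide $B$ into
four rectangles by halving both sides as evenly as possible, and continue
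for $J:=\lfloor\log_2\ell\rfloor\ge\log\ell$ generations. This gives
nonempty rectangles $B_\beta$, $|\beta|\le J$, with
$s(B_\beta)\le2\ell2^{-|\beta|}$. For $|\alpha|=J$, let $\xi_\alpha$ consist
of the potentials in $B_\alpha$.

Apply \eqref{cut} to $B_\beta\subseteq\gL_L$ and to $B_\beta\subseteq B$.
The term $\Phi(B_\beta)$ cancels, and we find that $\Phi_L-\Phi(B)$ differs
by at most $2Ks(B_\beta)$ from
\[
 \Phi(\gL_L\setminus B_\beta)-\Phi(B\setminus B_\beta),
\]
which does not depend on the potentials in $B_\beta$. The other terms of
$R_{L,\ell}$ do not depend on them either. Hence
$\osc_\beta R_{L,\ell}\le8K\ell2^{-|\beta|}$, and Theorem~\ref{TT} gives
\[
 \Var_BR_{L,\ell}\le CK^2\ell^2\eps(\ell)^2 .
\]
At most $2L\ell$ sites $x$ lie outside the squares of $\mathcal B$, and for
these $\Var_xR_{L,\ell}\le16K^2$ by \eqref{one}. Now apply \eqref{ES}, with
the squares and the remaining sites as variables.

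(ii): Let $s_L:=L^{-1}(\Var\Phi_L)^{1/2}$; thus $s_L\le4K$ by \eqref{ES} and
\eqref{one}. Let $\vartheta:=\lfloor L/\ell\rfloor\ell/L$, so
$0\le1-\vartheta\le\ell/L$. The variables $\Phi(B)$, $B\in\mathcal B$, are
independent copies of $\Phi_\ell$. Hence, by (i),
\[
 |s_L-\vartheta s_\ell|\le CK\bigl(\eps(\ell)+\sqrt{\ell/L}\bigr),
\]
and $\limsup_{L\to\infty}|s_L-s_\ell|\le CK\eps(\ell)$. Thus $(s_L)$ is a
Cauchy sequence, and its limit $\sigma$ satisfies
$|s_\ell-\sigma|\le CK\eps(\ell)$.

For the bound on $d_W$ we may assume $L\ge256$. Take
$\ell:=\lfloor\sqrt L\rfloor$ and $X_B:=(\Phi(B)-\E\Phi(B))/L$. By
\eqref{BD} and \eqref{one}, $\sum_B\E|X_B|^3\le CK^3\ell/L$. So, by
\eqref{BE}, $\sum_BX_B$ is within $CK(\ell/L)^{1/3}$ of
$\cN(0,\vartheta^2s_\ell^2)$. Adding the centred toll divided by $L$, and
replacing $\vartheta s_\ell$ by $\sigma$, each cost at most $CK\eps(L)$.
Finally, \eqref{BD} makes all powers of $L^{-1}(\Phi_L-\E\Phi_L)$ uniformly
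integrable.

(iii): Norms are in $L^2(\mu)$. For $u\in L^2(\mu)$, let
$U:=\sum_{x\in\gL_L}u(V_x)$. Then $\Var U\le L^2\|u\|^2$, and
\[
 \Cov(\Phi_L,U)=L^2\int h_Lu\dd\mu,\qquad
 \Cov(R_{L,\ell},U)=L^2\int(h_L-\vartheta^2h_\ell)u\dd\mu .
\]
By the Cauchy--Schwarz inequality and duality, $\|h_L\|\le s_L$ and
\[
 \|h_L-\vartheta^2h_\ell\|\le L^{-1}(\Var R_{L,\ell})^{1/2}
 \le CK\bigl(\eps(\ell)+\sqrt{\ell/L}\bigr).
\]
The conclusion follows as for $s_L$.
\end{proof}

\section{Proof of Theorem~\ref{TD}}\label{SpfD}

Let $g$ be the bounded density of $\mu$, and let $\gL=\gL_L$ with $L\ge2$.
For $x\in\gL$, put $H^x:=H_{\gL\setminus\{x\}}$ and
$b:=(a_{yx})_{y\in\gL\setminus\{x\}}$, and define
\begin{equation}\label{tau}
 \tau_x(z):=z+b^*(H^x-z)^{-1}b .
\end{equation}
This does not depend on $V_x$. The Schur complement of $H^x-z$ in
$H_\gL-z$ is $V_x-\tau_x(z)$, so
\begin{equation}\label{green}
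 \langle\delta_x,(H_\gL-z)^{-1}\delta_x\rangle
 =\frac{\det(H^x-z)}{\det(H_\gL-z)}=\frac1{V_x-\tau_x(z)} .
\end{equation}
For fixed real $E$, $\det(H^x-E)$ is a nonzero polynomial in the potentials,
so it is almost surely nonzero. Then $\tau_x(E)$ is real, and Sylvester's
law of inertia gives
\begin{equation}\label{inertia}
 N_\gL(E)=N_{\gL\setminus\{x\}}(E)+\mathbf 1\{V_x\le\tau_x(E)\}.
\end{equation}

Let $\nu_{L,E}$ be the average over $x\in\gL$ of the distributions of
$\tau_x(E)$, and let $F_{L,E}(v):=\nu_{L,E}([v,\infty))$. By
\eqref{inertia}, the function \eqref{hL} for $\Phi(\gL)=N_\gL(E)$ is
\begin{equation}\label{hF}
 h_{L,E}=F_{L,E}-\int F_{L,E}\dd\mu\qquad\text{$\mu$-a.e.}
\end{equation}
The same measure determines the density of states in finite volume, by the
following standard spectral averaging formula.

\begin{lemma}\label{Lrho}
The function $\rho_L(E):=\int g\dd\nu_{L,E}$ is a density of the measure
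$\mathrm dn_L$.
\end{lemma}

\begin{proof}
Fix the potentials other than $V_x$. Then $\tau_x$ is a rational function
with $\tau_x'\ge1$ between its real poles. Taking residues in \eqref{green},
we see that when $V_x=v$, the spectral measure of $H_\gL$ at $\delta_x$ has
an atom of size $1/\tau_x'(E)$ at each solution of $\tau_x(E)=v$, and no
other mass. For measurable $f\ge0$, a change of variables on each interval
between poles gives
\[
 \int g(v)\sum_{E:\,\tau_x(E)=v}\frac{f(E)}{\tau_x'(E)}\dd v
 =\int f(E)\,g(\tau_x(E))\dd E .
\]
Average over the other potentials and over $x$.
\end{proof}

Since $g$ is only measurable, we need uniform absolute continuity of the
measures $\nu_{L,E}$.

\begin{lemma}\label{Lac}
For all $x\in\gL$, $E\in\R$, $M>0$ and Borel sets $A\subseteq\R$, with
Lebesgue measure $|A|$,
\begin{align}
 \P(|\tau_x(E)-E|>M)&\le32\|g\|_\infty/M,\label{tight}\\
 \P(\tau_x(E)\in A)&\le\P(|V_0-E|>M)+4(M^2+3)\|g\|_\infty|A| .\label{ac}
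\end{align}
\end{lemma}

\begin{proof}
Write $\tau=\tau_x(E)$. Define $\psi$ on $\gL$ by $\psi(x):=1$ and
$\psi:=-(H^x-E)^{-1}b$ elsewhere. Then
\begin{equation}\label{psi}
 ((H_\gL-E)\psi)(y)=0\quad(y\ne x),\qquad
 \tau-E=-\sum_{y\in\gL,\,y\sim x}a_{xy}\psi(y).
\end{equation}
Let $y\ne x$. Differentiating \eqref{tau} gives
$\partial\tau/\partial V_y=-|\psi(y)|^2$. By \eqref{green}, $\tau$ is a
ratio of two affine functions of $V_y$, so it is either constant or
injective in $V_y$. Integrating first over $V_y$, we obtain for every
measurable $u\ge0$
\begin{equation}\label{cv}
 \E\bigl(|\psi(y)|^2u(\tau)\bigr)\le\|g\|_\infty\int u(v)\dd v .
\end{equation}

By \eqref{psi}, $(\tau-E)^2\le4\sum_{y\sim x}|\psi(y)|^2$. Thus
$\E((\tau-E)^2u(\tau))\le16\|g\|_\infty\int u$, and the choice
$u(v)=(v-E)^{-2}\mathbf 1\{|v-E|>M\}$ gives \eqref{tight}.

Next choose a neighbour $y\in\gL$ of $x$. The equation \eqref{psi} at $y$
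contains the term $a_{yx}\psi(x)$, which has modulus $1$. Hence, by the
Cauchy--Schwarz inequality,
\[
 1\le\bigl((V_y-E)^2+3\bigr)
 \Bigl(|\psi(y)|^2+\sum_{y'\in\gL\setminus\{x\},\,y'\sim y}|\psi(y')|^2\Bigr).
\]
On the event $|V_y-E|\le M$ the first factor is at most $M^2+3$. Multiply
by $\mathbf 1_A(\tau)$ and apply \eqref{cv} to each of the at most four
terms. This gives \eqref{ac}.
\end{proof}

\begin{lemma}\label{Llevel}
Let $\varphi\in L^1(\R)$, and suppose that $F(v):=\int_v^\infty\varphi$ is
$\mu$-a.e.\ constant. Then $\int g\varphi=0$.
\end{lemma}

\begin{proof}
Some level set $S$ of $F$ contains Lebesgue almost every point of
$\{g>0\}$. Only countably many points of $S$ are isolated, and $F'=0$ at
every other point of $S$ where $F$ is differentiable. Since $F'=-\varphi$
a.e., we have $\varphi=0$ a.e.\ on $\{g>0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TD}]
Let $I$ be a compact interval. By Lemma~\ref{Lac}, the measures $\nu_{L,E}$,
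$L\ge2$, $E\in I$, are tight and uniformly absolutely continuous. By the
Dunford--Pettis theorem, every sequence of them has a subsequence whose
densities converge weakly in $L^1(\R)$. Along such a subsequence the
integral of every bounded measurable function converges.

Fix $L$, and let $E_i\to E$. Then $\tau_x(E_i)\to\tau_x(E)$ almost surely,
so the only possible subsequential limit of $\nu_{L,E_i}$ is $\nu_{L,E}$.
Hence $\rho_L(E_i)\to\rho_L(E)$. Thus $\rho_L$ is continuous, and
$n_L'=\rho_L$ everywhere by Lemma~\ref{Lrho}.

Suppose that $(\rho_L)$ is not uniformly Cauchy on $I$. Then there are
$\delta>0$, $L_i,L_i'\to\infty$ and $E_i\in I$ such that
\begin{equation}\label{contra}
 |\rho_{L_i}(E_i)-\rho_{L_i'}(E_i)|\ge\delta .
\end{equation}
By passing to a subsequence, we may assume that the density of
$\nu_{L_i,E_i}-\nu_{L_i',E_i}$ converges weakly to some
$\varphi\in L^1(\R)$. Then $F_{L_i,E_i}-F_{L_i',E_i}$ converges pointwise
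and boundedly to $F(v):=\int_v^\infty\varphi$. On the other hand,
$N_\gL(E_i)$ is $9$-additive for every $i$, so Theorem~\ref{TG}(iii) gives
\[
 \|h_{L_i,E_i}-h_{L_i',E_i}\|_{L^2(\mu)}\le C\bigl(\eps(L_i)+\eps(L_i')\bigr)\to0 .
\]
By \eqref{hF}, $F$ is therefore $\mu$-a.e.\ constant. Lemma~\ref{Llevel}
yields
\[
 \rho_{L_i}(E_i)-\rho_{L_i'}(E_i)\to\int g\varphi=0,
\]
which contradicts \eqref{contra}.

Hence $\rho_L$ converges locally uniformly to a continuous function $\rho$.
Since $n_L\to n$, it follows that $n$ is differentiable with $n'=\rho$.
\end{proof}

\section{Proof of Theorem~\ref{TC}}\label{SpfC}

(i): This is Theorem~\ref{TG}(ii) applied to Example~\ref{Ef}. Joint
convergence follows by the Cram\'er--Wold device.

(ii): The uniform convergence is a special case of (i). We prove
\eqref{crit}. Suppose first that $n^0(E-v_+)<n^0(E-v_-)$. Since $n^0$ is
continuous, there are $v_-<v<v'<v_+$ with
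\[
 \delta:=n^0(E-v)-n^0(E-v')>0 .
\]
Fix $\ell$ with $\delta\ell^2-32\ell\ge1$, and let $B\subseteq\gL_L$ be a
square of side $\ell$. If $V\le v$ on $B$, then $N_B(E)\ge N_B^0(E-v)$. If
$V\ge v'$ on $B$, then $N_B(E)\le N_B^0(E-v')$. By \eqref{mean} for $V=0$,
and \eqref{cutN}, $N_L(E)$ is larger by at least $1$ in the first case than
in the second, for any fixed potentials outside $B$. Both cases have
positive probability. Hence the conditional expectation of $N_L(E)$ given
$(V_x)_{x\in B}$ has variance at least some $c>0$ that depends on neither
$L$ nor $B$. The lower bound in \eqref{ES} gives
$\Var N_L(E)\ge c\lfloor L/\ell\rfloor^2$, so $\sigma(E)>0$.

Suppose instead that $n^0(E-v_+)=n^0(E-v_-)$, and restrict the potentials
to the support of $\mu$. For every rectangle $B$,
\[
 N_B^0(E-v_+)\le N_B(E)\le N_B^0(E-v_-),
\]
and these bounds differ by at most $16s(B)$ by \eqref{mean}. By
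\eqref{cutN}, $\osc_BN_L(E)\le32s(B)$. Subdivide $\gL_L$ as in the proof of
Theorem~\ref{TG}(i). Then Theorem~\ref{TT} gives
$\Var N_L(E)\le CL^2\eps(L)^2$, so $\sigma(E)=0$.

For zero field, $n^0$ increases strictly from $0$ to $1$ on $[-4,4]$, which
gives the last assertion of (ii).

(iii): A fixed $E$ is almost surely not an eigenvalue of $H_{\gL_L}$, so
$\Var N_L(E)$ is continuous in $E$. By Theorem~\ref{TG}(ii), $\sigma(E)$ is
a uniform limit of continuous functions.

Suppose that $\sigma(E)=0$. Then $h_{L,E}\to0$ in $L^2(\mu)$ by
Theorem~\ref{TG}(iii). Let $\varphi$ be a weak subsequential limit of the
densities of $\nu_{L,E}$. By \eqref{hF}, $\int_v^\infty\varphi$ is
$\mu$-a.e.\ constant, and Lemma~\ref{Llevel} gives
$\rho(E)=\int g\varphi=0$. \qed

\appendix
\section{Gaussian and uniform potentials}\label{AH}

We prove Theorem~\ref{TH} by moving the potentials into the complex plane,
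a device used at large disorder in \cite{ET,CFS}. The size of the shift at
$y$ will be of order $1/|y|$. Its cost and its gain are then both powers of
the distance, as in the argument of McBryan and Spencer \cite{MS}. The gain
comes from an estimate of Combes--Thomas type \cite{CT}.

Let $Q_R:=\{y\in\Z^2:|y|_\infty\le R\}$, and let $\gL$ and $\gL'$ be squares
containing $Q_{R+1}$. Let $\Im z>0$, and consider complex potentials $W_y$
with $\Im W_y\le0$ and $W_0=0$. Let $\tau$ and $\tau'$ be the values of
$\tau_0(z)$ in \eqref{tau} for $\gL$ and $\gL'$. Put
$\beta_y:=\Im(z-W_y)>0$, and give each edge $yy'$ the length
\[
 \omega_{yy'}:=\tfrac1{16}\min(\beta_y,\beta_{y'},1).
\]
Let $d(y)$ be the resulting distance from $0$ to $y$, and let
$D:=\min_{y\notin Q_R}d(y)$.

\begin{lemma}\label{LCT}
We have $\Im\tau,\Im\tau'>0$. If $f$ is analytic in the upper half-plane and
$|f|\le1$, then $|f(\tau)-f(\tau')|\le Ce^{-2D}$, with $C$ absolute.
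\end{lemma}

\begin{proof}
Let $A$ and $A'$ be the restrictions of $H_0+W-z$ to $\gL$ and $\gL'$. As in
\eqref{psi}, there is $\psi$ with $\psi(0)=1$ and $A\psi=-\tau\delta_0$.
Transposition does not change the Schur complement, so there is also $\psi'$
with $\psi'(0)=1$ and $(A')^{\mathsf T}\psi'=-\tau'\delta_0$.

Take imaginary parts in
$\sum_ye^{2d(y)}\overline{\psi(y)}(A\psi)(y)=-\tau$. The diagonal of $A$
contributes $-S$, where $S:=\sum_y\beta_ye^{2d(y)}|\psi(y)|^2>0$. An edge
$yy'$ contributes in absolute value at most
\[
 |e^{2d(y)}-e^{2d(y')}|\,|\psi(y)\psi(y')|
 \le\sinh(\omega_{yy'})\bigl(e^{2d(y)}|\psi(y)|^2+e^{2d(y')}|\psi(y')|^2\bigr).
\]
Since $\sinh\omega_{yy'}\le\min(\beta_y,\beta_{y'})/8$, the edges together
contribute at most $S/2$. Hence $S\le2\Im\tau$. The corresponding sum for
$\psi'$ satisfies $S'\le2\Im\tau'$.

We may assume $D\ge1$. Let $\chi(y):=\min(1,(D-d(y))_+)$, so that
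$\chi(0)=1$ and $\chi=0$ outside $Q_R$. Then
\[
 \tau'-\tau=\sum_y\chi(y)\bigl(\psi'A\psi-\psi(A')^{\mathsf T}\psi'\bigr)(y)
 =\sum_{y,y'}\bigl(\chi(y)-\chi(y')\bigr)\psi'(y)a_{yy'}\psi(y').
\]
For neighbours, $|\chi(y)-\chi(y')|\le\sqrt{\beta_y\beta_{y'}}/16$, and the
difference vanishes unless $d(y),d(y')\ge D-2$. By the Cauchy--Schwarz
inequality,
\[
 |\tau-\tau'|\le Ce^{-2D}\sqrt{SS'}\le Ce^{-2D}\sqrt{\Im\tau\,\Im\tau'} .
\]
Finally, the Schwarz--Pick lemma gives
$|f(\tau)-f(\tau')|\le2|\tau-\tau'|/|\tau-\overline{\tau'}|$, and
$|\tau-\overline{\tau'}|\ge2\sqrt{\Im\tau\,\Im\tau'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH}]
Energies are restricted to a bounded interval. The constants $C$ may depend
on this interval and on $\mu$, while $c_1,c_2>0$ depend only on $\mu$.

\smallskip\noindent\emph{Step 1: The shift.}
Write $V_y=T(S_y)$, where $S_y$ has density $q$. In the Gaussian case, take
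$T(s)=m+\lambda s$ and $q$ the standard normal density. In the uniform case,
take $T(s)=m+\lambda\tanh s$ and $q(s)=1/(2\cosh^2s)$. Here $\lambda>0$.
Both $T$ and $q$ are analytic for $|\Im s|<1$. For real $s$ and
$0\le\eta\le1/2$,
\begin{equation}\label{shift}
 -\Im T(s-\ii\eta)\ge\eta w(s),\qquad|q(s-\ii\eta)|\le e^{2\eta^2}q(s),
\end{equation}
with $w(s)=\lambda$ and $w(s)=\lambda/(1+\cosh2s)$, respectively. In the
uniform case this follows from
$\Im\tanh(s-\ii\eta)=-\sin2\eta/(\cosh2s+\cos2\eta)$ and
$|\cosh(s-\ii\eta)|\ge\cosh s\cos\eta$.

Choose $w_0\in(0,1]$ with $\P(w(S_y)<w_0)\le2^{-20}$, and put
$\alpha:=w_0/2048$. Let $R=2^J$. Let $\eta_y:=\alpha2^{-j}$ on the annulus
$2^j\le|y|_\infty<2^{j+1}$, for $0\le j<J$, and $\eta_y:=0$ elsewhere. Then
$\sum\eta_y^2\le16\alpha^2J$. For $f$ as in Lemma~\ref{LCT},
$f(\tau)-f(\tau')$ is a bounded analytic function of the potentials in the
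closed lower half-plane. We may thus shift the contour for each $S_y$ by
$-\ii\eta_y$. By \eqref{shift} and Lemma~\ref{LCT},
\begin{equation}\label{cost}
 |\E f(\tau)-\E f(\tau')|\le Ce^{32\alpha^2J}\E e^{-2D},
\end{equation}
where the left-hand side refers to the real potentials $V_y$, and $D$ is
defined using $W_y=T(S_y-\ii\eta_y)$ for $y\ne0$.

\smallskip\noindent\emph{Step 2: The distance $D$.}
Call $y$ \emph{bad} if $w(S_y)<w_0$. Let $2\le j<J$ and $r:=2^j$. A
self-avoiding path from $0$ that leaves $Q_R$ has $r$ consecutive vertices
in the $j$th annulus. Suppose that fewer than $r/4$ of them are bad. Then at
least $r/4$ of the edges between them have no bad endpoint, and these have
total length at least $\alpha w_0/64$.

The probability that some self-avoiding path with $r$ vertices in the
annulus has at least $r/4$ bad vertices is at most
$16r^2\cdot4^r\cdot2^r\cdot2^{-5r}=16r^24^{-r}$. Different annuli are
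independent, so
\[
 \E e^{-2D}\le\prod_{j=2}^{J-1}\bigl(e^{-\alpha w_0/32}+16\cdot4^{j-2^j}\bigr)
 \le Ce^{-\alpha w_0J/32}.
\]
Since $32\alpha^2=\alpha w_0/64$, the right-hand side of \eqref{cost} is at
most $CR^{-c_1}$, uniformly in $z$ and $f$.

\smallskip\noindent\emph{Step 3: The rate of convergence.}
For $0<\delta\le1$, take
$f(\zeta):=\delta\int g(v)(v-\zeta-\ii\delta)^{-1}\dd v$. Then $|f|\le1$ in
the closed upper half-plane. On the real line $\Im f=\pi\delta g_\delta$,
where $g_\delta$ is the convolution of $g$ with the Poisson kernel of width
$\delta$. Let $z$ tend to a real $E$, and from now on let $\tau,\tau'$ denote
the values at $E$. We obtain
\[
 |\E g_\delta(\tau)-\E g_\delta(\tau')|\le CR^{-c_1}/\delta .
\]
In the Gaussian case, $\|g-g_\delta\|_\infty\le C\sqrt\delta$. In the uniform
case, $\|g-g_\delta\|_1\le C\sqrt\delta$, and $\tau,\tau'$ have densities
bounded by $C$, by \eqref{ac} with $M$ large. In both cases the choice
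$\delta=R^{-2c_1/3}$ gives
\[
 |\E g(\tau)-\E g(\tau')|\le CR^{-c_1/3}.
\]
Now let $R$ be a power of $2$ within a factor $2$ of $\sqrt L$, and let
$L'\ge L$. Apply the last bound with $\gL=\gL_{L'}-x$ and $\gL'=Q_{R+1}$.
This is possible for all but a fraction $O(R/L)$ of the sites
$x\in\gL_{L'}$. Hence, by Lemma~\ref{Lrho}, all $\rho_{L'}(E)$ with
$L'\ge L$ are within $CL^{-c_2}$ of the same number. Thus
$|\rho_L-\rho|\le CL^{-c_2}$.

\smallskip\noindent\emph{Step 4: H\"older continuity.}
Let $0<\delta\le1$. Displaying the dependence on $V$, we have
$\tau_x(E+\delta;V)=\delta+\tau_x(E;V-\delta)$. The distributions of $V$ and
$V-\delta$ on $\gL_L$ have total variation distance at most $CL^2\delta$.
Also $\E|g(\tau_x(E)+\delta)-g(\tau_x(E))|\le C\delta$, because $g$ is
Lipschitz in the Gaussian case, and by \eqref{ac} in the uniform case.
Hence $|\rho_L(E+\delta)-\rho_L(E)|\le CL^2\delta$, and
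\[
 |\rho(E+\delta)-\rho(E)|\le CL^{-c_2}+CL^2\delta .
\]
Taking $L$ of order $\delta^{-1/3}$ proves the theorem, with
$c=\min(c_2,1)/3$.
\end{proof}

\end{document}
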